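\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Gap}{Gap}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\lmin}{\lambda_{\min}}

\begin{document}
\title[A one-sided spectral condition for Glauber dynamics]{Locally-balanced Markov processes and a one-sided spectral condition for Glauber dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
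The spectral condition for fast mixing of Ising models restricts both ends of the spectrum of the interaction matrix $J$. We determine whether the lower end matters. For every external field, Glauber dynamics on $n$ spins has spectral gap at least $(1-\lambda_{\max}(\tanh J))/n$, where $\tanh$ acts entrywise. Nothing is assumed about negative eigenvalues, degrees or ranks. The condition $\lambda_{\max}(\tanh J)<1$ contains both the Dobrushin--Hayes condition and that of Eldan, Koehler and Zeitouni, and the threshold is optimal. The hyperbolic tangent cannot be dropped: sampling is NP-hard under $\lambda_{\max}(J)\le\varepsilon$ for every $\varepsilon>0$. The gap estimate follows from a Brascamp--Lieb inequality on the hypercube, valid for Hamiltonians of any degree, which we derive from an exact identity for the locally-balanced Markov jump process with square-root balancing function. We also prove entropy decay when the spectrum is bounded, treat antiferromagnets, diluted spin glasses and lattice Coulomb systems, and extend the criterion to arbitrary spin spaces.
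\end{abstract}

\maketitle

\section{Introduction}

Single-site Markov chains are the default tool for sampling binary vectors, and deciding when they converge quickly is a central question in probability, statistics and computer science. The standard example is Glauber dynamics, or the random-scan Gibbs sampler, for the Ising model
\begin{equation}\label{eq:ising}
\pi_{J,h}(x)\propto\exp\Big(\tfrac12\langle x,Jx\rangle+\langle h,x\rangle\Big),\qquad x\in\{-1,1\}^n,
\end{equation}
where $J$ is symmetric with zero diagonal. Two general conditions give a relaxation time of order $n$ for every field $h$. Dobrushin's condition, in the form due to Hayes \cite{hayes}, asks that the matrix $(\tanh|J_{ij}|)$ have largest eigenvalue below one, and so ignores the signs of the couplings. The spectral condition of Bauerschmidt and Bodineau \cite{bb} and of Eldan, Koehler and Zeitouni \cite{ekz} asks that
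\begin{equation}\label{eq:ekz}
\lmax(J)-\lmin(J)<1.
\end{equation}
It also yields entropy decay \cite{ei,ce,lee}. Its constant is optimal in the worst case \cite{kunisky,gkk}, although it can be enlarged when more is known about the position of the spectrum \cite{akv}.

The term $\lmin(J)$ in \eqref{eq:ekz} has no counterpart in $\mathbb R^n$. For a density proportional to $e^{H(x)-|x|^2/2}$ with $\nabla^2H\prec I$, the Brascamp--Lieb inequality \cite{bl} bounds the variance of $F$ by the mean of $\langle\nabla F,(I-\nabla^2H)^{-1}\nabla F\rangle$, and negative eigenvalues only help. The problem we address is whether the hypercube admits a one-sided criterion of this kind (see \cite{es} on the wider search for a discrete notion of log-concavity). To our knowledge only special cases were understood. Outlying negative eigenvalues can be handled at a cost exponential in their total size \cite{klr}. Better bounds are known for an outlier in the constant direction \cite{akv}, and for Glauber dynamics with a single outlier \cite{ms}. A large negative rank-one term can make sampling NP-hard \cite{klr}, but this does not decide the question, because deleting its diagonal creates large positive eigenvalues. For Hamiltonians of higher degree, the spectral gap estimates of \cite{abxy,univ} need a small two-sided bound on the Hessian.

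Locally-balanced Markov jump processes supply the missing tool. They originate in \cite{zanella,pg}, and their general theory is due to Livingstone, Vasdekis and Zanella \cite{lvz}. Such a process makes a move at rate $g(t)$, where $t$ is the ratio of target probabilities and $g(t)=tg(1/t)$. Glauber dynamics corresponds to a bounded $g$. In \cite{lvz} spectral gaps are passed from bounded to unbounded balancing functions by comparing Dirichlet forms. We go in the opposite direction: the unbounded choice $g(t)=\sqrt t$ obeys an exact second-order identity, and its Poisson equation carries the resulting bound back to Glauber dynamics without loss.

In Section~\ref{sec:def} we define the processes and prove this identity. In Section~\ref{sec:gap} we deduce that every $\pi\propto e^H$ on the hypercube satisfies
\begin{equation}\label{eq:BL}
\Var_\pi(F)\le\pi\Big(\big\langle\nabla F,(I-\tanh\nabla^2H)^{-1}\nabla F\big\rangle\Big)
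\end{equation}
whenever $\tanh\nabla^2H\prec I$, where derivatives are discrete and $\tanh$ acts entrywise, together with the matching spectral gap bound. Entropy decay is treated in Section~\ref{sec:ent} and examples in Section~\ref{sec:ex}. In Section~\ref{sec:sharp} we show that the threshold is sharp, and that no positive threshold for $\lmax(J)$ would do. The smallest eigenvalue can therefore be removed from \eqref{eq:ekz} once $J$ is replaced by $\tanh J$, and not before. Section~\ref{sec:disc} covers algorithms, general spin spaces and limitations. Longer arguments are deferred to the appendices.

The method has several antecedents. Bounding a spectral gap through the square of the generator is the integrated criterion of Bakry and \'Emery \cite{be}, and the duality step is the usual $L^2$ proof of the Brascamp--Lieb inequality (e.g.\ \cite{hs}). Bochner identities for jump processes were developed in \cite{bcdp}, and square-root rates were used for curvature bounds under weak interaction in \cite{ehmt}. One-sided conditions are known for continuum birth-and-death dynamics \cite{kko} and for the hard-core model \cite{ccyz}. Closest in spirit are two recent preprints \cite{wang,blo}, which use two-spin estimates to reach inverse temperature $1/2$, and slightly beyond, in the Sherrington--Kirkpatrick model. We describe these two from memory and have not been able to consult them. That model has also been analysed at criticality in zero field \cite{openai}, and we claim nothing new for it.

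\subsection{Notation}
Let $E=\{-1,1\}^n$ with $n\ge2$, and let $x^i$ be $x$ with its $i$th coordinate flipped. For $f:E\to\mathbb R$ set
\[
\partial_if(x):=\tfrac12x_i\big(f(x)-f(x^i)\big),
\]
which does not depend on $x_i$. Put $\nabla f=(\partial_if)_i$ and $\nabla^2f=(\partial_i\partial_jf)_{i,j}$. The latter is symmetric with zero diagonal.

We write $\pi(f)$ for the mean of $f$ under $\pi$, and $\Ent_\pi(f)=\pi(f\log f)-\pi(f)\log\pi(f)$. The conditional mean and entropy of $f$ given all coordinates but the $i$th are $P_if$ and $\Ent_i(f)$.

For a symmetric matrix $A$, $\|A\|$ is the operator norm and $w(A):=\lmax(A)-\lmin(A)$ is the spectral width, which is a seminorm. Scalar functions of matrices always act entrywise, and $A^{\circ m}$ is the entrywise $m$th power. By the Schur product theorem, if $K\succeq0$ has all diagonal entries equal to $c$, then
\begin{equation}\label{eq:schur}
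0\preceq K^{\circ m}\preceq c^{m-1}\|K\|\,I,\qquad m\ge1.
\end{equation}

\section{Definition and basic properties}\label{sec:def}

\subsection{Definition of the processes}
Fix any $H:E\to\mathbb R$ and let $\pi=e^H/Z$ be the associated probability measure.

\begin{definition}[Locally-balanced process on the hypercube]
Let $g:(0,\infty)\to(0,\infty)$ be a balancing function, so that $g(1)=1$ and $g(t)=tg(1/t)$. The associated locally-balanced process has generator
\[
L_gf(x):=\frac12\sum_{i=1}^n g\left(\frac{\pi(x^i)}{\pi(x)}\right)\big(f(x^i)-f(x)\big).
\]
\end{definition}

This is the process of \cite{lvz} whose base kernel flips a uniformly chosen coordinate, run at speed $n/2$. The balancing property says that $\pi(x)g(\pi(x^i)/\pi(x))$ does not depend on $x_i$. Hence the process is $\pi$-reversible, and it is clearly irreducible.

We need two balancing functions. For $g(t)=2t/(1+t)$ we have $L_g=n(P-I)$, where $P:=n^{-1}\sum_iP_i$ is the kernel of Glauber dynamics. This kernel is positive semi-definite on $L^2(\pi)$, and its spectral gap is
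\[
\Gap(P)=\inf_{F\text{ non-constant}}\frac{\sum_i\pi\big((F-P_iF)^2\big)}{n\Var_\pi(F)}.
\]
For $g(t)=\sqrt t$ we write $L:=L_g$. Then
\begin{equation}\label{eq:L}
-Lf=\sum_{i=1}^nx_i\,r_i\,\partial_if,\qquad r_i(x):=\sqrt{\frac{\pi(x^i)}{\pi(x)}}=e^{-x_i\partial_iH(x)}.
\end{equation}

\begin{definition}[Balanced Hessian]
The \emph{balanced Hessian} of $H$ is $T(x):=\tanh\nabla^2H(x)$. We set $\rho:=\max_{x\in E}\lmax(T(x))$.
\end{definition}

Our only structural hypothesis is the following.

\begin{assumption}\label{ass}
$\rho<1$.
\end{assumption}

\begin{remark}\label{rem:basic}
For the Ising model \eqref{eq:ising}, $T=\tanh J$ is constant. In general $T$ is unchanged by adding a linear function to $H$, and fixing some spins replaces it by a principal submatrix. So Assumption~\ref{ass} is stable under external fields and conditioning. Considering $2\times2$ principal submatrices also shows that $|T_{ij}|\le\rho$.
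\end{remark}

\subsection{A Bochner identity}
Local balance makes $\pi r_i$ constant on each edge of the cube in direction $i$. The square-root rates have a similar property on two-dimensional faces, after a correction that does not involve the local fields.

\begin{lemma}[Balance on faces]\label{lem:face}
For $i\ne j$, the function $\omega_{ij}:=\pi\,r_ir_j\,(1+x_ix_jT_{ij})$ is positive and depends on neither $x_i$ nor $x_j$.
\end{lemma}

\begin{proof}
Fix the other coordinates and write $s=x_i$, $t=x_j$. On this face $H=c+as+bt+\theta st$ for some constants $a,b,c$, with $\theta=\partial_i\partial_jH$. Therefore
\[
r_i=e^{-as-\theta st},\qquad r_j=e^{-bt-\theta st},\qquad 1+st\tanh\theta=\frac{e^{\theta st}}{\cosh\theta}.
\]
Multiplying these by $e^H/Z$ gives $\omega_{ij}=e^c/(Z\cosh\theta)$.
\end{proof}

\begin{proposition}[Bochner identity]\label{prop:bochner}
Let $f:E\to\mathbb R$ and $v_i:=r_i\partial_if$. Then
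\begin{equation}\label{eq:bochner}
\pi\big((Lf)^2\big)=\pi\big(\langle v,(I-T)v\rangle\big)+\sum_{i\ne j}\sum_{x\in E}\omega_{ij}(x)\big(\partial_i\partial_jf(x)\big)^2.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:L},
\[
(Lf)^2-\langle v,(I-T)v\rangle=\sum_{i\ne j}(x_ix_j+T_{ij})v_iv_j.
\]
Multiplied by $\pi(x)$, the $(i,j)$ term equals $\omega_{ij}\,x_ix_j\,\partial_if\,\partial_jf$. We sum it over one face in directions $i,j$, on which $\omega_{ij}$ is constant by Lemma~\ref{lem:face}. There $f=f_0+f_1s+f_2t+\kappa st$ with $\kappa=\partial_i\partial_jf$, and
\[
\sum_{s,t=\pm1}st\,\partial_if\,\partial_jf=\sum_{s,t=\pm1}st\,(f_1+\kappa t)(f_2+\kappa s)=\sum_{s,t=\pm1}\kappa^2.
\]
Summing over all faces and all pairs gives \eqref{eq:bochner}.
\end{proof}

\section{Mixing properties}\label{sec:mix}

We first turn Proposition~\ref{prop:bochner} into variance bounds and compare Assumption~\ref{ass} with earlier conditions. We then consider entropy, and finish with two examples.

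\subsection{The Brascamp--Lieb inequality and spectral gaps}\label{sec:gap}

\begin{theorem}[Brascamp--Lieb inequality and spectral gap]\label{thm:main}
Under Assumption~\ref{ass}, the following hold:
\begin{enumerate}
\item[(a)] Inequality \eqref{eq:BL} is valid for every $F:E\to\mathbb R$.
\item[(b)] Glauber dynamics satisfies $\Gap(P)\ge(1-\rho)/n$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F$ be non-constant. Since $L$ is irreducible and reversible on a finite set, there is an $f$ with $-Lf=F-\pi(F)$. Put $v_i=r_i\partial_if$. The last term of \eqref{eq:bochner} is non-negative, so
\begin{equation}\label{eq:energy}
\pi\big(\langle v,(I-T)v\rangle\big)\le\Var_\pi(F).
\end{equation}

For each $i$ let $c_i$ be any function that does not depend on $x_i$, and put $u_i:=x_i(F-c_i)$. None of $\pi r_i$, $\partial_if$ and $c_i$ depends on $x_i$, so $\pi(c_ix_iv_i)=0$. Consequently
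\[
\Var_\pi(F)=\pi\big(F\cdot(-Lf)\big)=\sum_i\pi\big((F-c_i)x_iv_i\big)=\pi\big(\langle u,v\rangle\big).
\]
As $I-T(x)$ is positive definite, the Cauchy--Schwarz inequality and \eqref{eq:energy} bound the right-hand side by $\pi(\langle u,(I-T)^{-1}u\rangle)^{1/2}\Var_\pi(F)^{1/2}$. Hence
\begin{equation}\label{eq:general}
\Var_\pi(F)\le\pi\big(\langle u,(I-T)^{-1}u\rangle\big).
\end{equation}

For (a) take $c_i(x)=(F(x)+F(x^i))/2$, which gives $u=\nabla F$. For (b) take $c_i=P_iF$. Since $(I-T)^{-1}\preceq(1-\rho)^{-1}I$, inequality \eqref{eq:general} then yields
\[
(1-\rho)\Var_\pi(F)\le\sum_i\pi\big((F-P_iF)^2\big).\qedhere
\]
\end{proof}

\begin{remark}
Part (b) is attained for every $\rho\in[0,1)$. With two spins, no field and $\tanh J_{12}=\rho$, the function $x_1+x_2$ is an eigenfunction of $I-P$ with eigenvalue $(1-\rho)/2$.
\end{remark}

\begin{remark}
Every non-decreasing balancing function satisfies $g(t)\ge\min(1,t)$, as observed in \cite{lvz}, and $\min(1,t)\ge t/(1+t)$. So every such $L_g$ has spectral gap at least $(1-\rho)/2$.
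\end{remark}

Applying part (a) to linear functions gives a correlation bound for couplings of arbitrary sign.

\begin{corollary}[Covariance bound]\label{cor:cov}
If $\lmax(\tanh J)<1$, then $\Cov(\pi_{J,h})\preceq(I-\tanh J)^{-1}$ for every $h\in\mathbb R^n$.
\end{corollary}

\subsubsection{Comparison with earlier conditions}

\begin{proposition}\label{prop:compare}
Let $A$ be symmetric with zero diagonal. The following hold:
\begin{enumerate}
\item[(a)] $\lmax(\tanh A)\le\lmax(\tanh|A|)$.
\item[(b)] If $w(A)\le1$, then $\lmax(\tanh A)\le\lmax(A)+\frac12|\lmin(A)|\le w(A)$.
\item[(c)] $\lmax(\tanh A)\le\lmax(A)+\frac13\max_i\sum_j|A_{ij}|^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), take absolute values in the quadratic form. For (c), use $|z-\tanh z|\le|z|^3/3$ and bound the norm of a symmetric matrix by its largest absolute row sum.

For (b) let $c=-\lmin(A)$, which lies in $[0,1]$ because $A$ has zero trace. The matrix $K=A+cI\succeq0$ has diagonal $c$, entries in $[-1,1]$ and norm $w(A)$. Write $\tan z=\sum_{k\ge0}a_kz^{2k+1}$, where $a_k>0$, $a_0=1$ and $a_1=1/3$. Then $\tanh z=\sum_k(-1)^ka_kz^{2k+1}$, and \eqref{eq:schur} gives
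\[
\tanh A+(\tanh c)I=\tanh K\preceq w(A)\Big(1+\sum_{k\ge2}a_kc^{2k}\Big)I.
\]
The sum is at most $c(\tan1-4/3)\le c/4$, while $\tanh c\ge3c/4$. Thus $\lmax(\tanh A)\le w(A)-c/2$.
\end{proof}

By (a), Assumption~\ref{ass} contains the Dobrushin--Hayes condition. By (b), Theorem~\ref{thm:main} implies the bound $\Gap(P)\ge(1-w(J))/n$ of \cite{ekz}. By (c), it applies to any Hamiltonian with $\|\nabla^2H(x)\|\le0.8$ for all $x$, since $0.8+0.8^3/3<1$. This gives an explicit constant in the spectral gap theorem of \cite{univ}.

\subsection{Entropy decay}\label{sec:ent}
For Ising models whose negative eigenvalues are bounded by any constant, the same threshold governs entropy.

\begin{theorem}[Approximate tensorisation of entropy]\label{thm:ent}
Let $\pi=\pi_{J,h}$ satisfy Assumption~\ref{ass}, and put $C:=\exp\{w(\tanh J)/(1-\rho)\}$. Then for all $F\ge0$,
\begin{equation}\label{eq:ate}
\Ent_\pi(F)\le C\sum_{i=1}^n\pi\big(\Ent_i(F)\big).
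\end{equation}
Consequently $\|P^k(x,\cdot)-\pi\|_{TV}^2\le\frac12e^{-k/(Cn)}\log(1/\pi(x))$ for all $x\in E$ and $k\in\mathbb N$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:ent}]
See Appendix~\ref{app:ent}.
\end{proof}

When $C$ is bounded and the fields are polynomial in $n$, the mixing time is therefore $O(n\log n)$.

\subsection{Examples}\label{sec:ex}

\subsubsection{Example 1: Antiferromagnets and diluted spin glasses}
Let $A_G$ be the adjacency matrix of a graph $G$. The antiferromagnet $J=-\beta A_G$ has $\tanh J=-(\tanh\beta)A_G$, which gives the following.

\begin{corollary}
On any graph and with any external field, Glauber dynamics for the antiferromagnetic Ising model satisfies
\[
n\Gap(P)\ge1-|\lmin(A_G)|\tanh\beta.
\]
\end{corollary}

The degrees do not appear. Line graphs, for instance, have $\lmin(A_G)\ge-2$, so their relaxation time is $O(n)$ for every fixed $\beta$ with $\tanh\beta<1/2$. Here $J$ may have a growing number of unbounded negative eigenvalues.

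Now let $G$ be a random $d$-regular graph with $d\ge3$ fixed. With high probability $|\lmin(A_G)|\le2\sqrt{d-1}+o(1)$ \cite{friedman}, and the same bound holds for the norm of $A_G$ with independent uniform signs on its edges \cite{mop}. By Theorem~\ref{thm:ent}, both the antiferromagnet and the spin glass with couplings $\pm\beta$ mix in $O(n\log n)$ steps, for all polynomially bounded fields, when
\[
\tanh\beta<\frac1{2\sqrt{d-1}}.
\]
The ranges previously known to us from spectral methods are $\beta\sqrt{d-1}<1/4$ and $\beta\sqrt{d-1}<0.295$ respectively (\cite{akv,klr}, see also the account in \cite{dky}). For $d\ge6$ the new range also goes beyond the tree uniqueness condition $(d-1)\tanh\beta<1$.

\subsubsection{Example 2: Lattice Coulomb and Riesz systems}
Index the spins by a finite set $\Lambda\subset\mathbb Z^D$, and let $J_{ij}=-\beta|i-j|^{-s}$ for $i\ne j$, where $s>0$. With $D=3$, $s=1$ and a random field this is the Coulomb glass \cite{efros}. For $s\le D$ the interaction is not summable. On growing cubes both $w(J)$ and $\lmax(\tanh|J|)$ then diverge, so the two classical conditions fail at every temperature.

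\begin{proposition}[Volume-independent relaxation]\label{prop:riesz}
For all $D\ge1$ and $s>0$ there is a $\beta_0>0$ such that $\Gap(P)\ge1/(2|\Lambda|)$ for every $\beta\in[0,\beta_0]$, every finite $\Lambda\subset\mathbb Z^D$ and every external field.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:riesz}]
See Appendix~\ref{app:riesz}.
\end{proof}

\section{Sharpness of the condition}\label{sec:sharp}

Since $\tanh z=z+O(z^3)$, one might expect $\lmax(J)<1$, or at least a small enough $\lmax(J)$, to suffice for fast mixing. This is false, even though $\lmax(J)\le\varepsilon$ forces $|J_{ij}|\le\varepsilon$ for all $i,j$.

\begin{theorem}[Sharpness]\label{thm:hard}
For every $\varepsilon>0$ there is a $C_\varepsilon<\infty$ with the following property. Consider either of two classes of zero-field Ising models with rational couplings:
\[
\text{\upshape(i)}\ \ \lmax(J)\le\varepsilon\ \text{ and }\ \|J\|\le C_\varepsilon,\qquad\qquad\text{\upshape(ii)}\ \ \lmax(\tanh J)\le1+\varepsilon.
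\]
Then:
\begin{enumerate}
\item[(a)] The class contains models with $n\to\infty$ and $\Gap(P)\le e^{-\Omega(n)}$.
\item[(b)] Unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time algorithm samples every model in the class to within total variation distance $1/4$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
See Appendix~\ref{app:hard}.
\end{proof}

\begin{remark}
Case (ii) is essentially the result of \cite{gkk}, and our reduction follows the same pattern. The new case is (i). It rests on a concave quadratic Hamiltonian that breaks the spin-flip symmetry. The Hamiltonian penalises disagreement between many block magnetisations, each of which is an odd integer, and this pushes their common value away from zero.
\end{remark}

\section{Discussion}\label{sec:disc}

\subsection{Use in sampling and counting}
Suppose that $\lmax(\tanh J)\le1-\delta$, and start Glauber dynamics at a point $x^*$ maximising $\langle h,x\rangle$. By Remark~\ref{rem:basic}, $|J_{ij}|\le\frac12\log(2/\delta)$, so
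\[
\log\frac1{\pi(x^*)}\le n\log2+\sum_{i,j}|J_{ij}|\le n^2\log\frac2\delta.
\]
The usual bound $\|P^k(x^*,\cdot)-\pi\|_{TV}\le\pi(x^*)^{-1/2}e^{-k\Gap(P)}$ shows that $\delta^{-1}n\big(n^2\log(2/\delta)+\log(1/\epsilon)\big)$ steps give accuracy $\epsilon$, whatever the field and the negative spectrum. The class is closed under fixing spins, so the reduction from counting to sampling of \cite{jvv} also gives a fully polynomial randomised approximation scheme for the partition function. With Theorem~\ref{thm:hard}, this places a computational threshold exactly at $\lmax(\tanh J)=1$.

\subsection{Extension to general spin spaces}
For the Ising model, $\pi r_i$ is the weight of a configuration after spin $i$ has been deleted. In this form the balancing idea makes sense for any spin space. Let $(S_i,\mu_i)$ be probability spaces, which carry the external fields, and let
\begin{equation}\label{eq:mayer}
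\pi(dx)\propto\prod_{i<j}\big(1+T_{ij}(x_i,x_j)\big)\prod_i\mu_i(dx_i),
\end{equation}
where each $\log(1+T_{ij})$ is bounded and measurable. Let $T(x)$ be the symmetric matrix with zero diagonal and entries $T_{ij}(x_i,x_j)$.

\begin{theorem}[General pair interactions]\label{thm:general}
If $T(x)\preceq\rho I$ for all $x$ and some $\rho<1$, then the random-scan Gibbs sampler for \eqref{eq:mayer} has spectral gap at least $(1-\rho)/n$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
See Appendix~\ref{app:general}.
\end{proof}

As an illustration, take the $q$-state Potts model with pair weights $\exp(J_{ij}\mathbb I\{x_i=x_j\})$. These are proportional to $1+\tau_{ij}\langle e_{x_i},e_{x_j}\rangle$, where $e_1,\dots,e_q$ are unit vectors with pairwise inner products $-1/(q-1)$ and
\[
\tau_{ij}=\frac{(q-1)(e^{J_{ij}}-1)}{e^{J_{ij}}+q-1}.
\]
By the Schur product theorem we may take $\rho=\lmax(\tau)$. The antiferromagnet on any graph therefore has $n\Gap(P)\ge1-(1-e^{-\beta})|\lmin(A_G)|$, for all $q$ and all fields.

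\subsection{Limitations}
The constant in Theorem~\ref{thm:ent}, unlike the spectral gap, depends on the smallest eigenvalue, and we do not know whether it must. Moreover, Assumption~\ref{ass} is sharp as a worst-case condition only. We do not claim that it locates the dynamical transition of the particular models in Section~\ref{sec:ex}.

\appendix

\section{Proof of Theorem~\ref{thm:ent}}\label{app:ent}

Let $\mathcal C(J)$ be the least constant for which \eqref{eq:ate} holds for $\pi_{J,h}$, for all $h$ and $F$. Entropy tensorises under product measures, so $\mathcal C(0)=1$. The next lemma is one step of the localisation argument of \cite{bb,ce,lee}, and we include its proof for completeness.

\begin{lemma}\label{lem:step}
Let $J,J'$ be symmetric with zero diagonal and let $b=w(J-J')$. If $\Cov(\pi_{J',h})\preceq\chi I$ for all $h$, and $b\chi<1$, then $\mathcal C(J)\le\mathcal C(J')/(1-b\chi)$.
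\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
By continuity we may take $F>0$. Let $B=J-J'-\lmin(J-J')I$, so that $0\preceq B\preceq bI$. Draw $X\sim\pi_{J,h}$ and put $Y=B^{1/2}X+\xi$, with $\xi$ an independent standard Gaussian vector. Given $Y=y$, the law of $X$ is $\pi^y:=\pi_{J',h+B^{1/2}y}$. The density $p$ of $Y$ satisfies
\[
-\nabla_y^2\log p(y)=I-B^{1/2}\Cov(\pi^y)B^{1/2}\succeq(1-b\chi)I.
\]
The Bakry--\'Emery logarithmic Sobolev inequality \cite{be}, applied to $\phi(y):=\pi^y(F)$, therefore gives
\[
\Ent_p(\phi)\le\frac1{2(1-b\chi)}\,\mathbb E\,\frac{|\nabla_y\phi(Y)|^2}{\phi(Y)}.
\]

Now $\nabla_y\phi=\phi\,B^{1/2}\Delta$, where $\Delta$ is the mean of the probability measure $F\pi^y/\phi(y)$ minus the mean of $\pi^y$. The log-Laplace transform of $\pi^y$ has Hessian at most $\chi I$ everywhere. By the variational formula for relative entropy, for every $a\in\mathbb R^n$,
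\[
\langle a,\Delta\rangle\le\frac{\Ent_{\pi^y}(F)}{\phi(y)}+\frac\chi2|a|^2.
\]
Taking $a=\Delta/\chi$ shows that $|\nabla_y\phi|^2/\phi\le2b\chi\Ent_{\pi^y}(F)$. The chain rule for entropy now gives
\[
\Ent_\pi(F)=\Ent_p(\phi)+\mathbb E\Ent_{\pi^Y}(F)\le\frac{\mathbb E\Ent_{\pi^Y}(F)}{1-b\chi}\le\frac{\mathcal C(J')}{1-b\chi}\sum_i\mathbb E\Ent\big(F(X)\mid X_{-i},Y\big),
\]
where $X_{-i}=(X_j)_{j\ne i}$. By Jensen's inequality, removing $Y$ from the conditioning can only increase each summand.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ent}]
Let $T=\tanh J$ and $J_s:=\artanh(sT)$ for $s\in[0,1]$. Corollary~\ref{cor:cov} gives $\Cov(\pi_{J_s,h})\preceq(1-s\rho)^{-1}I$ for all $h$.

The matrix $K=\rho I-T\succeq0$ has diagonal $\rho$ and norm $w(T)$. For odd $m$ we have $K^{\circ m}=\rho^mI-T^{\circ m}$, so \eqref{eq:schur} gives $w(T^{\circ m})\le\rho^{m-1}w(T)$. Since $\frac{d}{ds}J_s=\sum_{k\ge0}s^{2k}T^{\circ(2k+1)}$, it follows that
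\[
w\Big(\frac{d}{ds}J_s\Big)\le\frac{w(T)}{1-s^2\rho^2}\le\frac{w(T)}{1-s\rho}.
\]
Apply Lemma~\ref{lem:step} to consecutive points of a partition of $[0,1]$, and let the mesh tend to zero. This yields
\[
\log\mathcal C(J)\le\int_0^1\frac{w(T)}{(1-s\rho)^2}\,ds=\frac{w(T)}{1-\rho},
\]
which is \eqref{eq:ate}. Finally, by convexity of entropy and the chain rule,
\[
\Ent_\pi(PF)\le\frac1n\sum_i\Ent_\pi(P_iF)=\Ent_\pi(F)-\frac1n\sum_i\pi(\Ent_i(F))\le\Big(1-\frac1{Cn}\Big)\Ent_\pi(F).
\]
Iterating from $F=\mathbb I_{\{x\}}/\pi(x)$ and using Pinsker's inequality gives the total variation bound.
\end{proof}

\section{Proof of Proposition~\ref{prop:riesz}}\label{app:riesz}

\begin{proof}
Let $\beta\le1$ and write $\tanh z=\sum_{k\text{ odd}}t_kz^k$, so that $t_1=1$ and $\sum_k|t_k|\beta^k=\tan\beta$. The formula $r^{-a}=\Gamma(a/2)^{-1}\int_0^\infty u^{a/2-1}e^{-ur^2}du$ gives, for $r\ge1$,
\[
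\tanh(\beta r^{-s})=\int_0^\infty e^{-ur^2}m(u)\,du,\qquad m(u):=\sum_{k\text{ odd}}\frac{t_k\beta^ku^{ks/2-1}}{\Gamma(ks/2)}.
\]
The same calculation with absolute values justifies exchanging the sum and the integral, and shows that $\int_0^\infty e^{-u}|m(u)|\,du\le\tan\beta$. We split the integral at $u=1$.

Since $\Gamma\ge1/2$ on $(0,\infty)$, for $u\le1$ we have
\[
m(u)\ge u^{s/2-1}\Big(\frac\beta{\Gamma(s/2)}-2(\tan\beta-\beta)\Big),
\]
which is non-negative once $\beta$ is small in terms of $s$. The matrix $K_{ij}:=\int_0^1e^{-u|i-j|^2}m(u)\,du$ is then a positive mixture of Gaussian kernels, so $K\succeq0$. Its diagonal entries are at most $e\tan\beta$.

For $u,r\ge1$ we have $ur^2\ge u+r^2-1$, so the integral over $(1,\infty)$ has modulus at most $e^{1-r^2}\tan\beta$. Thus every entry of $\tanh J+K$, including those on the diagonal, has modulus at most $e^{1-|i-j|^2}\tan\beta$. It follows that
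\[
\lmax(\tanh J)\le\|\tanh J+K\|\le\tan\beta\sum_{z\in\mathbb Z^D}e^{1-|z|^2}.
\]
This is at most $1/2$ for small $\beta$, and Theorem~\ref{thm:main}(b) applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:hard}}\label{app:hard}

We begin with the model behind case (i). Take $M$ blocks of $R$ spins each. Let $s_a$ be the sum of the spins in block $a$, put $y:=M^{-1}\sum_as_a$, and for $c>0$ define
\begin{equation}\label{eq:gadget}
\mu(x)\propto\exp\Big(-\frac c2\sum_{a=1}^M(s_a-y)^2\Big).
\end{equation}
The exponent equals $-\frac12\langle x,Kx\rangle$, where $0\preceq K\preceq cRI$ and $K$ has constant diagonal $c(1-1/M)$. So $\mu$ is a zero-field Ising model with $J=c(1-1/M)I-K$, and
\begin{equation}\label{eq:gadgetspec}
\lmax(J)\le c,\qquad\|J\|\le cR.
\end{equation}

\begin{lemma}\label{lem:gadget}
For all $c>0$ and $\eta\in(0,1/2)$ there are an odd $R$ and an $\alpha>0$ such that, for all large $M$,
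\begin{equation}\label{eq:phases}
\mu\big(\big||y|-1\big|>\eta\big)\le e^{-\alpha M}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
Given $x\sim\mu$, draw $\tau\sim N(y,1/(cM))$. The joint density of $(x,\tau)$ is proportional to $\prod_aG(s_a-\tau)$, where $G(z)=e^{-cz^2/2}$. For odd $R$, the density of $\tau$ is therefore proportional to $\vartheta_R^M$, where
\[
\vartheta_R(t):=\sum_{s\text{ odd}}b_R(s)G(s-t),\qquad b_R(s):=\binom R{(R+s)/2}\Big/\binom R{(R+1)/2}.
\]
The weights $b_R(s)\in[0,1]$ are even in $s$ and non-increasing in $|s|$, and $b_R(1)>b_R(3)$. For $u>0$, shifting the index of summation and pairing $k$ with $-k$ gives
\[
\vartheta_R(u-1)-\vartheta_R(u+1)=\sum_{k>0,\ k\text{ even}}\big(b_R(k-1)-b_R(k+1)\big)\big(G(k-u)-G(k+u)\big)>0.
\]
Since $\vartheta_R$ is even, all its global maximisers lie in $[-1,1]$.

As $R\to\infty$ through odd values, $b_R(s)\to1$ for each $s$. Hence $\vartheta_R$ converges uniformly on $[-1,1]$ to $\vartheta_\infty(t)=\sum_{s\text{ odd}}G(s-t)$. By Poisson summation, $\vartheta_\infty$ is a cosine series in $t-1$ with period $2$ and strictly positive coefficients. Its only maximisers in $[-1,1]$ are thus $\pm1$. We may therefore fix $R$ so that every global maximiser of $\vartheta_R$ is within $\eta/4$ of $\{-1,1\}$.

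The function $\vartheta_R$ is continuous, integrable and vanishes at infinity. Its supremum over $\{t:||t|-1|\ge\eta/2\}$ is strictly below its maximum, so $\tau$ lies in this set with probability $e^{-\Omega(M)}$. Also $\mathbb P(|\tau-y|>\eta/2)\le2e^{-cM\eta^2/8}$. Together these give \eqref{eq:phases}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
It is NP-hard to approximate the maximum cut of a graph within some constant factor below one (e.g.\ \cite{hastad}). Fix $\eta>0$ so small that $1-8\eta$ exceeds this factor.

For class (i), let $\mu$ be the model \eqref{eq:gadget} with rational $c\le\varepsilon/2$ and with $R$ from Lemma~\ref{lem:gadget}, and put $C_\varepsilon=cR+\varepsilon$. For class (ii), let $\mu$ be the Curie--Weiss model on $M$ spins with $J_{ij}=\beta/M$, for a rational $\beta\in(1,1+\varepsilon/2]$. Its mean spin concentrates exponentially near two points $\pm m_\beta\ne0$ \cite{ellis}, and we let $y$ be the mean spin divided by a close rational approximation of $m_\beta$. In both cases $\mu$ is invariant under $x\mapsto-x$, the variable $y$ is a fixed multiple of $M^{-1}\sum_ix_i$ and is bounded uniformly in $M$, and \eqref{eq:phases} holds. The model $\mu$ lies in the relevant class, by \eqref{eq:gadgetspec} in case (i) and by bounding row sums in case (ii).

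For (a), take $F=\mathbb I\{y>0\}$. By symmetry and \eqref{eq:phases}, $\Var_\mu(F)\to1/4$. One flip changes $y$ by $O(1/M)$, so for large $M$ the function $F-P_iF$ vanishes outside the event in \eqref{eq:phases}. Hence $\Gap(P)\le5e^{-\alpha M}$ for large $M$, while the number of spins is proportional to $M$.

For (b), take a graph with $m$ vertices, $\ell\ge1$ edges and maximum cut $\mathrm{OPT}$. We may assume that $m$ is large, by adding isolated vertices. Set $M=m^6$, place an independent copy of $\mu$ at each vertex $u$, and reweight the product measure by
\[
W:=\exp\Big(-\sqrt M\sum_{uv\text{ an edge}}y_uy_v\Big).
\]
The result is a zero-field Ising model of size polynomial in $m$ with rational couplings. The added couplings have absolute row sums $O(m/\sqrt M)\le\varepsilon/2$, so the model stays in the class.

Let $\mathcal G$ be the event that $||y_u|-1|\le\eta$ for all $u$. Since $|\log W|=O(m^5)$, the complement of $\mathcal G$ has probability at most $m\exp(-\alpha m^6+O(m^5))=o(1)$ after reweighting. On $\mathcal G$ put $\sigma_u=\operatorname{sign}(y_u)$. Then $|y_uy_v-\sigma_u\sigma_v|\le3\eta$, and so
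\[
\big|\log W-\sqrt M\,(2\operatorname{cut}(\sigma)-\ell)\big|\le3\eta\ell\sqrt M.
\]
Under the product measure conditioned on $\mathcal G$, the vector $\sigma$ is uniform by symmetry. Comparing with an optimal cut, the reweighted measure therefore satisfies
\[
\mathbb P\big(\operatorname{cut}(\sigma)\le\mathrm{OPT}-4\eta\ell\,\big|\,\mathcal G\big)\le2^m\exp\big(-8\eta\ell\sqrt M+6\eta\ell\sqrt M\big)=o(1).
\]
As $\mathrm{OPT}\ge\ell/2$, a sampler with error $1/4$ would find a cut of size at least $(1-8\eta)\mathrm{OPT}$ with probability at least $3/4-o(1)$. This would imply $\mathrm{NP}=\mathrm{RP}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}\label{app:general}

\begin{proof}
Let $\mu=\bigotimes_i\mu_i$ and $p=d\pi/d\mu$. Define
\[
r_i:=\prod_{j\ne i}(1+T_{ij})^{-1},\qquad D_if:=f-\int f\,d\mu_i,\qquad-L:=\sum_ir_iD_i.
\]
The $D_i$ are commuting orthogonal projections on $L^2(\mu)$. The function $pr_i$ does not depend on $x_i$, so $L$ is bounded and self-adjoint on $L^2(\pi)$, with $\pi(f\cdot(-Lf))=\sum_i\pi(r_i(D_if)^2)$. The functions $p$ and $r_i$ are bounded above and away from zero. By the Efron--Stein inequality for $\mu$, the operator $L$ therefore has some positive spectral gap. Hence for every $F\in L^2(\pi)$ there is an $f\in L^2(\pi)$ with $-Lf=F-\pi(F)$.

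Put $v_i=r_iD_if$, so that $\sum_iv_i=F-\pi(F)$ and $P_iv_i=0$. For $i\ne j$, the positive function $\omega_{ij}:=p\,r_ir_j(1+T_{ij})$ depends on neither $x_i$ nor $x_j$. Integrating first over these two coordinates gives
\[
\pi\big((1+T_{ij})v_iv_j\big)=\int\omega_{ij}\,D_if\,D_jf\,d\mu=\int\omega_{ij}\,(D_iD_jf)^2\,d\mu\ge0.
\]
Consequently
\[
\Var_\pi(F)=\pi\Big(\big(\textstyle\sum_iv_i\big)^2\Big)\ge\pi\big(\langle v,(I-T)v\rangle\big)\ge(1-\rho)\,\pi(|v|^2).
\]
On the other hand, since $P_iv_i=0$,
\[
\Var_\pi(F)=\sum_i\pi\big((F-P_iF)v_i\big)\le\Big(\sum_i\pi\big((F-P_iF)^2\big)\Big)^{1/2}\pi(|v|^2)^{1/2}.
\]
The last two displays give $(1-\rho)\Var_\pi(F)\le\sum_i\pi((F-P_iF)^2)$, as required.
\end{proof}

\end{document}
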